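\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qlbar}{\overline{\Q}_l}
\newcommand{\Flbar}{\overline{\F}_l}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\rbar}{\bar r}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\psibar}{\bar\psi}
\newcommand{\chibar}{\bar\chi}
\newcommand{\ebar}{\bar\epsilon}
\newcommand{\Wgeom}{W^{\mathrm{geom}}}
\newcommand{\Wexp}{W^{\mathrm{explicit}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
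\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\begin{document}
\title{Geometric Serre weights for unitary groups of any rank.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $l$ be an odd prime, and let $\rbar$ be a mod $l$ Galois representation arising from a definite unitary group of rank $n$. Assume that $\rbar$ has adequate image and a potentially diagonalizable automorphic lift. We prove that $\rbar$ is modular of every Serre weight predicted by the components of the Emerton--Gee stack through its restrictions at $l$. These restrictions are arbitrary, and so is the ramification of $l$. The weights in question are exactly those in which $\rbar$ has automorphic lifts of arbitrarily small slope. The case $n=2$ contains the main theorem of Barnet-Lamb, Gee and Geraghty \cite{BLGG}.
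\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
\subsection{}
The weight part of Serre's conjecture asks in which weights a given mod $l$ Galois representation is modular. For definite unitary groups of rank two, Barnet-Lamb, Gee and Geraghty proved that a modular representation $\rbar$ with adequate image is modular of every weight in a set $\Wexp(\rbar)$, whatever its behaviour at $l$ (Theorem A of \cite{BLGG}). Gee, Liu and Savitt later showed that no other weights occur \cite{GLS}.

In higher rank the algebraic representation lifting a Serre weight usually has reducible reduction. The method of \cite{BLGG} then shows that some constituent is a modular weight, but does not say which \cite{BLGGn}. The ordinary weights of an ordinary modular representation were treated by Gee and Geraghty \cite{GG}. Under genericity hypotheses, Le, Le Hung, Levin and Morra determined the weights of tame representations when $l$ is unramified \cite{LLLM}, and proved the modularity of the extremal weights with no restriction on ramification \cite{extr}. For $n=3$ and $l\ge5$, Bartlett, Le Hung and Levin describe the weights in terms of Breuil--M\'ezard cycles, whose supports remain to be computed in general \cite{BLL}. When $l$ is unramified, Bhatt, Gee and Kisin give an upper bound in any rank without genericity \cite{BGK}.

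Here we prove a lower bound in any rank which, like that of \cite{BLGG}, applies to every local representation. The irreducible components of the reduced Emerton--Gee stack \cite{EG} are labelled by Serre weights. Let $\Wgeom(\rbar)$ consist of the labels of the components through the restrictions of $\rbar$ at $l$, together with their Steinberg shifts (Definition \ref{defn:geom}). For $n=2$ this is $\Wexp(\rbar)$. Our main result is the following (Theorem \ref{thm:main}); the terminology is explained in Section \ref{sec:defs}.

\begin{ithm}
Let $l>2$ and $n\ge2$. Let $F$ be an imaginary CM field with $\zeta_l\notin F$, such that $F/F^+$ is unramified at all finite places and split above $l$. If $n$ is even, assume that $4\mid n[F^+:\Q]$. Let $\rbar:G_F\to\GL_n(\Flbar)$ be potentially diagonalizably modular, with $\rbar(G_{F(\zeta_l)})$ adequate. Then $\rbar$ is modular of every weight in $\Wgeom(\rbar)$.

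More precisely, for a Serre weight $a$ with lift $\lambda$ the following are equivalent.
\begin{enumerate}
\item $a\in\Wgeom(\rbar)$.
\item No power of the Hecke operator $T$ at $l$ kills the spaces $S(U,F_a)_\m$ for all good levels $U$.
\item $\rbar$ has automorphic lifts of weight $\lambda$, level prime to $l$ and arbitrarily small slope.
\end{enumerate}
\end{ithm}

``Potentially diagonalizably modular'' means that some automorphic lift is potentially diagonalizable at $l$, as in \cite{BLGGn}. It is the same as ``modular'' if $n=2$, or if $n=3$ and $l\ge5$ (Proposition \ref{prop:auto}). In particular the case $n=2$ contains Theorem A of \cite{BLGG}. We do not remove this hypothesis in general, but we show that it follows from (3) for any one weight, so that the theorem cannot hold without it. Nor do we claim that all modular weights are geometric. The theorem says that $T$ is nilpotent in every other weight, uniformly in the level.

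The proof has three steps. First, if a local representation lies on a given component of the stack, then it has a family of potentially crystalline lifts whose slopes tend to zero. The family need not contain an ordinary point.

The second and main step is to show that, for a suitable Hodge type, such families are potentially diagonalizable. We follow Kisin's idea of comparing components through the connectedness of a variety of lattices \cite{Kis09}; see also \cite{Gee}, and \cite{BLL}, where torus fixed points are used for the same purpose. Those papers need a normal resolution of the crystalline deformation ring. We avoid this by using ordinary points to identify components, and by moving between them in characteristic $l$. After a ramified base change, any bounded family of $\varphi$-modules can be used for this.

Finally, we localise the patched module of \cite{six} at the uniformiser of the ring of diamond operators. Over the resulting valuation ring the family becomes ordinary. We can then change the weight, and isolate the top constituent, by Hida theory as in \cite{GG}.

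Section \ref{sec:defs} introduces the modular forms and the stacks. Section \ref{sec:lift} proves the result on potential diagonalizability, using a connectedness statement whose proof occupies Appendix \ref{app}. Section \ref{sec:weights} discusses the set $\Wgeom$ and exhibits explicit weights in it. The global results are in Section \ref{sec:main}.

\subsection{Notation and conventions}
Throughout, $l>2$. We write $\val$ for the valuation on $\Qlbar$ with $\val(l)=1$. We let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_l$, with uniformiser $\varpi$ and residue field $\F$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$.

The letter $K$ denotes a finite extension of $\Q_l$, with uniformiser $\pi_K$ and residue field $k$ of order $q=l^f$. We identify characters of the Weil group with characters of $K^\times$, so that $\pi_K$ corresponds to a geometric Frobenius $\phi$. Thus $\epsilon(x)=|x|N_{K/\Q_l}(x)$. For $\sigma:k\hookrightarrow\Flbar$, let $\omega_\sigma$ be the character $x\mapsto\sigma(\bar x)^{-1}$ of $\cO_K^\times$. The local Langlands correspondence is normalised as $\pi\mapsto\mathrm{rec}(\pi\otimes|\det|^{(1-n)/2})$.

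The relation $\sim$ and the term \emph{potentially diagonalizable} are as in \cite[\S1.4]{BLGGT}. We use the following facts recorded there. The relation $\sim$ respects direct sums. A crystalline $\rho$ is connected to its twist by any unramified character with trivial reduction. If its reduction is semisimple, it is also connected to the sum of the graded pieces of any invariant filtration. Adequacy is as in \cite[Definition A.1.1]{BLGG}; it implies irreducibility.

\section{Definitions}\label{sec:defs}
\subsection{}
Let $F$ be an imaginary CM field satisfying the conditions of Theorem A. Let $G/F^+$ be a unitary group of rank $n$ which splits over $F$, is quasi-split at all finite places and is compact at infinity (see \cite[\S2]{BLGGn}). For each place of $F^+$ above $l$ we fix one place of $F$ above it, and ``$v\mid l$'' will refer to these places. Thus $G(F_l^+)=\prod_{v\mid l}\GL_n(F_v)$, and we put $U_l=\prod_{v\mid l}\GL_n(\cO_{F_v})$.

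A \emph{good level} is a sufficiently small compact open subgroup $U=U^lU_l$ which is a product of local factors, hyperspecial at the inert places. For $J\subset U_l$ open and $W$ a finite $\cO$-module with a continuous action of $J$, let $S(U^lJ,W)$ be the space of algebraic modular forms on $G$. It is exact in $W$. Given an irreducible $\rbar:G_F\to\GL_n(\F)$, a subscript $\m$ denotes localisation at the ideal attached to $\rbar$ in the Hecke algebra at almost all split places.

Let $\Z^n_+$ be the set of non-increasing $n$-tuples of integers. A \emph{Serre weight} for $K$ is an element $a\in(\Z_+^n)^{\Hom(k,\Flbar)}$ with all $a_{\sigma,i}-a_{\sigma,i+1}\le l-1$. Let $F_a$ be the irreducible representation of $\prod_\sigma\GL_n$ with highest weight $a$. Its restriction to $\GL_n(k)$ is irreducible, and two weights are \emph{equivalent} if these restrictions are isomorphic. A \emph{lift} of $a$ is an element $\lambda\in(\Z^n_+)^{\Hom(K,\Qlbar)}$ with $\lambda_\tau=a_\sigma$ for one $\tau$ above each $\sigma$, and $\lambda_\tau=0$ for the other $\tau$. For $\mu\in(\Z^n_+)^{\Hom(K,\Qlbar)}$, let $W_\mu$ be the tensor product of the dual Weyl modules over $\cO$ of highest weights $\mu_\tau$. Its lowest weight is $w_0\mu$. Global weights are tuples of local ones indexed by $v\mid l$.

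An \emph{automorphic lift} of $\rbar$ is a lift attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$ which is unramified at the inert places. By base change, these are the Galois representations attached to the eigenforms in the spaces $S(U^lJ,W_\mu)_\m\otimes\Qlbar$ (see \cite[\S2]{BLGGn}).

\begin{defn}
We say that $\rbar$ is \emph{modular of weight $a$} if $S(U,F_a)_\m\ne0$ for some good level $U$, and \emph{modular} if this holds for some $a$. It is \emph{potentially diagonalizably modular} if it has an automorphic lift which is potentially diagonalizable at every $v\mid l$.
\end{defn}

For $v\mid l$ and $1\le j\le n$, put $\gamma_{v,j}=\diag(\pi_{F_v}1_j,1_{n-j})$. The endomorphism $p_{v,j}=(w_0\lambda)(\gamma_{v,j})^{-1}\gamma_{v,j}$ preserves $W_\lambda$. Hence the operators
\[T_{v,j}=(w_0\lambda)(\gamma_{v,j})^{-1}[U_l\gamma_{v,j}U_l],\qquad T=\prod_{v,j}T_{v,j}\]
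act on $S(U,W_\lambda)$.

\begin{lem}\label{lem:hecke}
Let $\lambda$ lift $a$, and choose a composition series of $W_\lambda/\varpi$ as an algebraic representation. The induced filtration of $S(U,W_\lambda/\varpi)$ is stable under the $T_{v,j}$. Exactly one composition factor is $F_a$, and $T$ vanishes on the graded pieces belonging to the others.
\end{lem}
\begin{proof}
Modulo $\varpi$, the map $p_{v,j}$ is the projection onto a sum of weight spaces. The weights $\nu$ which occur in this sum are those for which the sum of the first $j$ entries of $\nu-w_0a$, taken over all embeddings at $v$, is zero. So $p_{v,j}$ preserves every algebraic subrepresentation, and the filtration is stable. If a composition factor has highest weight $a'<a$, then one of these sums is positive for $\nu=w_0a'$. It is then positive for every weight of that factor, which is therefore killed by $p_{v,j}$.
\end{proof}

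This defines $T$ on $S(U,F_a)$; it is the product of the usual generators of the mod $l$ Hecke algebras.

\subsection{}
A \emph{type} for $K$ is a pair $\xi=(\mu,\theta)$, with $\mu\in(\Z^n_+)^{\Hom(K,\Qlbar)}$ and $\theta=(\theta_1,\dots,\theta_n)$ an ordered tuple of characters $k^\times\to\Qlbar^\times$. Put
\[h_{\tau,j}=\mu_{\tau,n+1-j}+j-1,\qquad x^{h_j}=\prod_\tau\tau(x)^{h_{\tau,j}},\]
and let $\xi_j$ be the character $\theta_j(x)x^{-h_j}$ of $\cO_K^\times$. A representation $\rho$ of $G_K$ \emph{has type $\xi$} if it is potentially crystalline, with Hodge--Tate weights $h_{\tau,j}$ and inertial type $\bigoplus\theta_j$. For such a $\rho$ we put $t_0=1$ and
\[t_j(\rho)=\pi_K^{-(h_1+\dots+h_j)}\tr\bigl(\phi\mid(\wedge^j\WD(\rho))^{I_K=\theta_1\cdots\theta_j}\bigr).\]
The \emph{slope} of $\rho$ is $\val(t_1\cdots t_n)$. The slope of an automorphic lift of level prime to $l$ is the sum of its slopes at the places $v\mid l$. By local-global compatibility, the eigenvalue of $T_{v,j}$ on the corresponding eigenform is
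\begin{equation}\label{eq:Tt}
\epsilon(\phi)^{j(j-1)/2}\,t_j .
\end{equation}

The Newton polygon lies above the Hodge polygon, and $\val(t_j)$ is at least the distance between them at $j$. In particular $t_j$ is integral. If $\theta$ is trivial and the Newton polygon has a vertex at $j$, then $\val(t_j)$ equals this distance.

If all the $t_j$ are units, the two polygons coincide, so the slope filtration consists of weakly admissible submodules. Thus the slope is zero exactly when $\rho$ is \emph{ordinary}: it has a full invariant flag with graded pieces $\psi_1$ (the subobject), $\psi_2,\dots,\psi_n$ such that $\psi_j|_{\cO_K^\times}=\xi_j$. In this case
\begin{equation}\label{eq:ord}
\overline{t_j(\rho)}=\psibar_1\cdots\psibar_j(\phi).
\end{equation}
Conversely, any representation with such a flag is potentially semistable \cite[Proposition 1.28]{Nek}, and the characters of its Weil--Deligne representation are $\alpha_j=\psi_jx^{h_j}$. We call the $\psi_j$ \emph{unlinked} if no $\alpha_i/\alpha_j$ equals $|\cdot|$. In that case the monodromy operator vanishes, so the representation has type $\xi$. Comparing valuations shows that
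\begin{equation}\label{eq:link}
\alpha_i/\alpha_j=|\cdot|\ \Longrightarrow\ j=i+1,\quad \mu_{\tau,n-i}=\mu_{\tau,n+1-i}\text{ for all }\tau,\quad\psi_i=\epsilon\psi_{i+1}.
\end{equation}

Let $\kappa$ be the weight with $\kappa_\tau=(n-1,\dots,1,0)$ for all $\tau$. Its Hodge--Tate weights are $0,2,\dots,2n-2$, and in weight $\kappa$ the $\psi_j$ are always unlinked.

Given $\rhobar:G_K\to\GL_n(\Flbar)$, let $R^\xi_{\rhobar}$ be Kisin's lifting ring of type $\xi$. Its generic fibre is regular \cite{Kis08}. A \emph{component of type $\xi$} for $\rhobar$ is a geometrically irreducible component of this generic fibre.

\begin{defn}
A component is \emph{almost ordinary} if the infimum of the slopes of its points is zero.
\end{defn}

\subsection{}
For a Serre weight $b$, put
\begin{gather*}
\chibar_{b,j}=\ebar^{\,1-j}\prod_\sigma\omega_\sigma^{b_{\sigma,n+1-j}},\\
\Sigma(b)=\{1\le j<n:\ b_{\sigma,n-j}-b_{\sigma,n+1-j}=l-1\text{ for all }\sigma\}.
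\end{gather*}
Let $\cX=\cX_K$ be the reduced Emerton--Gee stack of rank $n$ over $\Flbar$. We recall the following from Theorems 5.5.12, 6.5.1 and 6.6.3 of \cite{EG}.

\begin{thm}\label{thm:EG}
The stack $\cX$ is algebraic, of finite type and equidimensional. Its $\Flbar$-points are the representations $G_K\to\GL_n(\Flbar)$, and the semisimple ones are closed. Its irreducible components $\cX_b$ are indexed by the Serre weights up to equivalence. Each $\cX_b$ has a dense open substack $\cU_b$ with the following properties.
\begin{enumerate}
\item Each point of $\cU_b$ has a unique full invariant flag, and the graded pieces $\psibar_j$ restrict to $\chibar_{b,j}$ on inertia.
\item For $j\in\Sigma(b)$ we have $\psibar_j=\ebar\psibar_{j+1}$, and the extension of $\psibar_{j+1}$ by $\psibar_j$ is tr\`es ramifi\'ee.
\item The $\psibar_j(\phi)$ define a dominant morphism from $\cU_b$ to the subvariety of $\mathbb{G}_m^n$ cut out by the equalities in (2).
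\end{enumerate}
\end{thm}

We shrink $\cU_b$ so that $\psibar_j(\phi)\neq\ebar\psibar_{j+1}(\phi)$ for $j\notin\Sigma(b)$. Next we assemble the components of type $\xi$, for varying $\rhobar$, into a stack.

\begin{prop}\label{prop:Y}
There is a reduced algebraic stack $\cY=\cY_K^\xi$, finite over $\cX$, with regular functions $t_1,\dots,t_n$, such that the following hold.
\begin{enumerate}
\item Every irreducible component of $\cY$ has the dimension of $\cX$.
\item The fibre over $\rhobar$ is the set of components $C$ of type $\xi$ for $\rhobar$. The value of $t_j$ at $(\rhobar,C)$ is the reduction of $t_j(\rho)$, for any $\rho\in C$.
\item Let $Q\in\cO[t_1,\dots,t_n]$. Then $(\rhobar,C)$ is in the closure of $\{Q\ne0\}$ if and only if $\inf_C\val(Q)=0$.
\item For $L/K$ finite, restriction to $G_L$ defines a morphism from $\cY^\xi_K$ to the stack for $L$ and the restricted type, lying over $\cX_K\to\cX_L$.
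\end{enumerate}
\end{prop}
\begin{proof}
By \cite[\S4.8]{EG}, the representations of type $\xi$ form a $\varpi$-adic formal algebraic stack $\mathfrak X$, flat and of finite type over $\cO$. Its versal rings are the $R^\xi_{\rhobar}$, and its reduced special fibre is a union of irreducible components of $\cX$. Let $\Spf A\to\mathfrak X$ be a smooth chart. Then $A[1/l]$ is a regular affinoid algebra. Its ring $A^\circ$ of power-bounded elements is the normalisation of $A$, and is finite over $A$. The formation of $A^\circ$ commutes with smooth base change. After enlarging $\cO$, it also commutes with extension of $\cO$, by the reduced fibre theorem. So the $A^\circ$ glue to a finite cover of $\mathfrak X$, and we let $\cY$ be its reduced geometric special fibre. Point (1) is clear.

The Weil--Deligne representations form a family on the rigid generic fibre of $\mathfrak X$ (see \cite[\S\S5.2, 6.1.9]{EGH}, and compare \cite{Lee}). Thus $t_j\in A[1/l]$, and $t_j\in A^\circ$ because its values are integral. By excellence, the completed local rings $B$ of $A^\circ$ are, up to formal variables, the normalisations of the irreducible components of the $R^\xi_{\rhobar}$. This gives (2).

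The first condition in (3) says that $Q$ is not nilpotent in $B/\varpi$. By \cite[Proposition 7.3.6]{dJ}, an element of $B[1/l]$ lies in $B$ if and only if all its values are integral. Applying this to the elements $Q^N/\varpi$ gives (3).

Finally, restriction is a morphism of Emerton--Gee stacks \cite[\S3.7]{EG}. It preserves the potentially crystalline substacks, as one sees on versal rings. It lifts to the normalisations because $A^\circ$ is functorial in $A[1/l]$.
\end{proof}

\section{A lifting theorem}\label{sec:lift}
\subsection{}
We begin by relating almost ordinary components to the $\cX_b$.

\begin{defn}
A type $\xi=(\mu,\theta)$ is \emph{adapted} to $b$ if $\bar\xi_j=\chibar_{b,j}$ for all $j$, and if for each $j\in\Sigma(b)$ there is a $\tau$ with $\mu_{\tau,n-j}>\mu_{\tau,n+1-j}$. We put
\[Q_b=t_1\cdots t_n\prod_{1\le j<n,\ j\notin\Sigma(b)}\bigl(t_j^2-\epsilon(\phi)t_{j-1}t_{j+1}\bigr).\]
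\end{defn}

For each $b$ there is a unique $\theta$ such that $(\kappa,\theta)$ is adapted to $b$. The following consequence of \eqref{eq:link} will be used twice. Suppose that $\xi$ is adapted to $b$, that $\psi_j$ is a unit-valued character extending $\xi_j$, and that $Q_b$ is a unit at $t_j=\psi_1\cdots\psi_j(\phi)$. Then the $\psi_j$ are unlinked.

\begin{lem}\label{lem:comp}
Let $\rhobar:G_K\to\GL_n(\Flbar)$ be continuous.
\begin{enumerate}
\item If $\rhobar\in\cX_b$ and $\xi$ is adapted to $b$, then $\rhobar$ has a component $C$ of type $\xi$ with $\inf_C\val(Q_b)=0$. In particular $C$ is almost ordinary.
\item Let $C$ be an almost ordinary component of type $\xi$ for $\rhobar$. Then there are a weight $b$ to which $\xi$ is adapted, and an irreducible component $\cZ$ of $\cY$ through $(\rhobar,C)$, such that $\cZ$ maps onto $\cX_b$ and $Q_b$ is not identically zero on $\cZ$.
\end{enumerate}
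\end{lem}
\begin{proof}
(1) We first show that each $\rhobar'\in\cU_b$ has an ordinary lift of type $\xi$. Suppose that the $j$-th step $\rhobar'_j$ of its flag has been lifted to $\rho'_j$. Choose a lift $\psi$ of $\psibar_{j+1}$ extending $\xi_{j+1}$. We lift the extension class successively to $H^1(G_K,\rho'_j\otimes\psi^{-1}\bmod\varpi^r)$. The obstructions lie in $H^2(G_K,\rhobar'_j\otimes\psibar_{j+1}^{-1})$, which is dual to $\Hom_{G_K}(\rhobar'_j,\ebar\psibar_{j+1})$. Since the flag is unique, $\rhobar'_j$ has exactly one quotient of dimension one, namely $\psibar_j$. So this group vanishes if $j\notin\Sigma(b)$.

If $j\in\Sigma(b)$, it maps isomorphically to the line $H^2(G_K,\ebar)$. Multiply $\psi$ by the unramified character sending $\phi$ to $1+\varpi^rz$. This changes the obstruction by $\pm\bar z$ times the cup product of an unramified generator with the tr\`es ramifi\'ee class. That cup product is non-zero, so we can remove the obstruction at each stage, and the process converges.

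The diagonal characters of the resulting lift are unlinked, so it has type $\xi$. By \eqref{eq:ord}, the image of $\{Q_b\ne0\}\subset\cY$ contains $\cU_b$. As $\cY\to\cX$ is finite, the image of its closure contains $\cX_b$. Now apply Proposition \ref{prop:Y}(3).

(2) By Proposition \ref{prop:Y}(3), $(\rhobar,C)$ lies on an irreducible component $\cZ$ on which $t_1\cdots t_n$ is not identically zero. For reasons of dimension $\cZ$ maps onto some $\cX_b$. A general point of $\cZ$ therefore comes from an ordinary lift of a point of $\cU_b$. By the uniqueness of the flag, $\bar\xi_j=\chibar_{b,j}$, and $Q_b$ is non-zero at this point.

Suppose that $j\in\Sigma(b)$ and $\mu_{\tau,n-j}=\mu_{\tau,n+1-j}$ for all $\tau$. Then $\theta_j=\theta_{j+1}$, so the extension of $\psi_{j+1}$ by $\psi_j$ is a twist of an ordinary Barsotti--Tate representation. Its reduction is then peu ramifi\'ee, a contradiction. So $\xi$ is adapted to $b$.
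\end{proof}

In the next two statements, $\zeta_l\in K$ and $\xi=(\kappa,1)$. A \emph{block filtration} of $\rhobar$ is an invariant filtration with graded pieces $\chibar_1^{\oplus m_1},\dots,\chibar_r^{\oplus m_r}$, where the $\chibar_i$ are distinct unramified characters. Its \emph{eigenvalues} $\beta_1,\dots,\beta_n$ are the $\chibar_i(\phi)$, in order and with multiplicity.

\begin{lem}\label{lem:rigid}
If $\rhobar$ has a block filtration with eigenvalues $\beta_j$, then exactly one point of $\cY$ above $\rhobar$ satisfies $t_j=\beta_1\cdots\beta_j$ for all $j$.
\end{lem}
\begin{proof}
We must show that the ordinary lifts with $\psibar_j(\phi)=\beta_j$ form exactly one component. They form a union of components by Proposition \ref{prop:Y}(2). If there is a single block, such lifts exist, each is connected to the sum of its diagonal characters, and any two of these sums are connected.

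In general, let $R_i$ be the geometrically irreducible quotient of the lifting ring of the $i$-th block obtained in this way, with the appropriate shift of the Hodge--Tate weights. Since $\ebar=1$, we have $H^2(G_K,\chibar_i/\chibar_{i'})=0$ for $i\ne i'$. So the ring of block upper triangular lifts of $\rhobar$ with diagonal blocks in the $R_i$ is formally smooth over $\widehat\bigotimes R_i$. It is therefore geometrically irreducible. All of its points are ordinary of type $\xi$. Conversely, the flag of any of the lifts in question reduces to a refinement of the block filtration, since the $\chibar_i$ are distinct. So that lift is strictly equivalent to a point of this ring.
\end{proof}

We call the points of $\cY$ given by this lemma \emph{rigid}. The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{prop:connect}
For $i=1,2$, let $\Gamma_i$ be a smooth connected curve over $\Flbar$, with a closed point $s_i$ and a morphism $y_i:\Gamma_i\to\cY$. Suppose that $y_i(s_i)$ lies above the trivial representation, and that all other closed points of $\Gamma_i$ map to rigid points. Suppose also that the same functions $t_j$ vanish at $y_1(s_1)$ and at $y_2(s_2)$. Then these two points become equal over a finite extension of $K$.
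\end{prop}

We now return to an arbitrary $K$.

\begin{thm}\label{thm:pd}
Every point of an almost ordinary component of type $(\kappa,\theta)$ is potentially diagonalizable.
\end{thm}
\begin{proof}
Let $C$ be such a component for $\rhobar$, and take $b$ and $\cZ$ as in Lemma \ref{lem:comp}(2). We compare $C$ with an explicit family. By \cite[\S\S3--4]{BLZ}, applied in weight $3$, there is a two-dimensional representation of $G_{\Q_l}$ over $\Z_l[[x]]$ whose specialisation $V_x$, for $\val(x)>0$, is crystalline with Hodge--Tate weights $0,2$ and Frobenius polynomial $X^2-xX+l^2$. The representation $V_0$ is induced from the unramified quadratic extension $\Q_{l^2}$.

Choose a finite extension $L$ of $K(\zeta_l)\Q_{l^2}$ such that $\rhobar$ and $\overline V_0$ are trivial on $G_L$, and the $\theta_j$ are trivial on $I_L$. We may also assume that every continuous unipotent representation $G_{K(\zeta_l)}\to\GL_n(\Flbar)$ is trivial on $G_L$. Indeed, their images have bounded exponent and nilpotency class, and $G_{K(\zeta_l)}$ is topologically finitely generated.

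\emph{The first curve.} Cut $\{1,\dots,n\}$ into intervals at the indices outside $\Sigma(b)$. At a point of $\cU_b$, the subquotient belonging to each interval is scalar on $G_L$. By Theorem \ref{thm:EG}(3), on a dense open substack these scalar characters of $G_L$ are distinct. They are unramified, since $\bar\xi_j=\chibar_{b,j}$. So the points of a dense open substack of $\cZ$ become rigid over $L$. Choose a smooth curve mapping to $\cZ$, with one point going to $(\rhobar,C)$ and the others going to this open substack. Its image in $\cY_L$ is our first curve. Let $0=n_0<n_1<\dots<n_r=n$ be the indices $j$ for which $t_j$ is non-zero at the marked point of $\cY_L$, and put $m_i=n_i-n_{i-1}$.

\emph{The second curve.} Write $\mathrm{ur}(c)$ for the unramified character of $G_L$ sending $\phi$ to $c$, and put
\[\rho_x=\bigoplus_{i=1}^r\mathrm{ur}((1+x)^i)\otimes\epsilon^{-2n_{i-1}}\otimes\Sym^{m_i-1}V_x|_{G_L}.\]
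These are lifts of the trivial representation, of type $(\kappa,1)$, and they lie on a single component $C'$. This component is diagonalizable, because $\rho_0$ has a full invariant flag. The Newton and Hodge polygons of $\rho_x$ meet exactly at the $n_i$. So $t_j$ is a unit on $C'$ exactly when $j$ is one of the $n_i$.

If $\val(x)$ is small, the roots of $X^2-xX+l^2$ are $x$ and $l^2/x$, up to factors congruent to $1$ modulo $l$. Let $f_L$ be the residue degree of $L$. For $n_{i-1}<j\le n_i$ it follows that
\[t_j/t_{j-1}=(1+x)^i\,x^{f_L(m_i+1-2(j-n_{i-1}))},\]
up to a constant unit and a factor congruent to $1$ modulo $l$. The ratio of any two of these rational functions of $x$ is non-constant modulo $l$. Hence
\[Q=t_1\cdots t_n\prod_{j<j'}(t_jt_{j'-1}-t_{j'}t_{j-1})\]
satisfies $\val Q(\rho_x)\to0$ as $\val(x)\to0$. By Proposition \ref{prop:Y}(3), the point of $\cY_L$ given by $C'$ is in the closure of $\{Q\ne0\}$. Every point of $\{Q\ne0\}$ is rigid, so this gives a second curve.

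By Proposition \ref{prop:connect}, the restrictions of $C$ and $C'$ to some finite extension of $L$ lie on the same component. The theorem follows.
\end{proof}

\begin{thm}\label{thm:lift}
Suppose that $\rbar:G_F\to\GL_n(\Flbar)$ is potentially diagonalizably modular and that $\rbar(G_{F(\zeta_l)})$ is adequate. For each $v\mid l$, let $C_v$ be an almost ordinary component of some type $(\kappa,\theta_v)$ for $\rbar|_{G_{F_v}}$. Then $\rbar$ has an automorphic lift $r$ with $r|_{G_{F_v}}\in C_v$ for all $v\mid l$.
\end{thm}
\begin{proof}
Under these hypotheses on $\rbar$, Theorem A.4.1 of \cite{BLGG} (with $F'=F$) says the following. Let $\mathcal T$ be a finite set of split places, containing those above $l$ and those where the given automorphic lift ramifies. Choose local lifts $\rho_v$ for $v\in\mathcal T$ which, for $v\mid l$, are potentially diagonalizable with distinct Hodge--Tate weights. Then there is an automorphic lift $r$, unramified outside $\mathcal T$, with $r|_{G_{F_v}}\sim\rho_v$ for all $v\in\mathcal T$. By Theorem \ref{thm:pd} we may take $\rho_v\in C_v$ for $v\mid l$. At the other places we use the restrictions of the given lift.
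\end{proof}

\section{Geometric Serre weights}\label{sec:weights}
\subsection{}
Write $b\preceq a$ if $\chibar_{a,j}=\chibar_{b,j}$ for all $j$ and $\Sigma(b)\subset\Sigma(a)$. This says that $a$ is obtained from $b$ by a shift in the sense of \cite[\S7.4]{GHS}: some gaps which are $0$ at every embedding are replaced by $l-1$ at every embedding. If $\lambda$ lifts $a$, then $b\preceq a$ if and only if $(\lambda,1)$ is adapted to $b$. Apart from the shifts, the following definition is that of \cite{LLLM}.

\begin{defn}\label{defn:geom}
For $\rhobar:G_K\to\GL_n(\Flbar)$, let $\Wgeom(\rhobar)$ be the set of Serre weights $a$ such that $\rhobar\in\cX_b$ for some $b\preceq a$. For a global $\rbar$, put $\Wgeom(\rbar)=\prod_{v\mid l}\Wgeom(\rbar|_{G_{F_v}})$.
\end{defn}

These sets are never empty. They can also be described without stacks.

\begin{prop}\label{prop:slope}
Let $\lambda$ lift $a$. Then $a\in\Wgeom(\rhobar)$ if and only if $\rhobar$ has lifts of type $(\lambda,1)$ of arbitrarily small slope.
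\end{prop}
\begin{proof}
There are only finitely many components of type $(\lambda,1)$, so the second condition says that one of them is almost ordinary. Now use the two parts of Lemma \ref{lem:comp}.
\end{proof}

\begin{prop}\label{prop:two}
If $n=2$, then $\Wgeom(\rhobar)$ is the set $\Wexp(\rhobar)$ of \cite{BLGG}.
\end{prop}
\begin{proof}
By \cite{GLS}, we have $a\in\Wexp(\rhobar)$ if and only if $\rhobar$ has a lift of type $(\lambda,1)$. By the main theorem of \cite{CEGS}, the $\rhobar$ with this property form one irreducible component of $\cX$ if $\Sigma(a)$ is empty, and two otherwise. This is also the number of classes of weights $b\preceq a$. By Proposition \ref{prop:slope}, each of these $\cX_b$ is among those components.
\end{proof}

From this we obtain explicit geometric weights in every rank. Let $0=n_0<\dots<n_r=n$, and let $a^{(i)}$ be the Serre weight formed by the entries $a_{\sigma,n+1-j}$ with $n_{i-1}<j\le n_i$.

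\begin{prop}\label{prop:parabolic}
Suppose that $\rhobar$ has an increasing filtration with graded pieces $\rhobar_i$ of dimension $n_i-n_{i-1}$. Assume that either the filtration splits, or $\Hom_{G_K}(\rhobar_i,\rhobar_{i'}\otimes\ebar)=0$ for all $i<i'$. If $a^{(i)}\in\Wgeom(\rhobar_i\otimes\ebar^{\,n_{i-1}})$ for every $i$, then $a\in\Wgeom(\rhobar)$.
\end{prop}
\begin{proof}
Let $\lambda$ lift $a$. By Proposition \ref{prop:slope}, $\rhobar_i$ has a crystalline lift $\rho_i$ with Hodge--Tate weights $h_{\tau,j}$ for $n_{i-1}<j\le n_i$, whose Newton polygon is as close as we like to its Hodge polygon. In the split case, put $\rho=\bigoplus\rho_i$.

In the other case the groups $H^2(G_K,\Hom(\rhobar_{i'},\rhobar_i))$ vanish for $i<i'$. So $\rhobar$ lifts to a successive extension $\rho$ of the $\rho_i$. At each stage the extension class lies in $H^1(G_K,V)$, where $V$ is crystalline with negative Hodge--Tate weights and $H^2(G_K,V)=0$. Comparing dimensions gives $H^1_f(G_K,V)=H^1(G_K,V)$, so $\rho$ is crystalline.

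In both cases the Newton polygon of $\rho$ is close to its Hodge polygon. It therefore has a vertex at every $j$, and the slope of $\rho$ is small. Apply Proposition \ref{prop:slope} again.
\end{proof}

\section{The main theorems}\label{sec:main}
\subsection{}
In this subsection $\rbar$ has an automorphic lift and $\rbar(G_{F(\zeta_l)})$ is adequate. Fix a good level $U$ such that this lift has tame level $U^l$. Types and weights are now tuples indexed by $v\mid l$, and $Q_b=\prod_vQ_{b_v}$.

We recall the Taylor--Wiles patching of \cite[\S2]{six}, carried out at all places above $l$ as in \cite[\S3.2]{BHS}. It produces a ring $\Lambda=\cO[[\Z_l^g]][[z_1,\dots,z_s]]$, and a $\Lambda$-algebra $R_\infty$ which is a power series ring over a completed tensor product of local lifting rings. It also produces an $R_\infty[G(F_l^+)]$-module $M_\infty$ which is finite projective over $\Lambda[[U_l]]$. For $J$ and $W$ as in Section \ref{sec:defs}, put
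\[\cP(J,W)=\bigl(\Hom^{\mathrm{cts}}_\Lambda(M_\infty,\Lambda)\otimes_\cO W\bigr)^J.\]
The Hecke operators at $l$ act on these modules by the usual formulae, and commute with $R_\infty$. We need the following three properties. In the first two, $W$ is free over $\cO$ (respectively killed by $\varpi$).

\begin{enumerate}
\item[(P1)] The functor $\cP(J,-)$ is exact, and $\cP(J,W)$ is finite free over $\Lambda$ (respectively $\Lambda/\varpi$).
\item[(P2)] Let $\mathfrak b\subset\Lambda$ be an open ideal. There is a $T$-equivariant isomorphism $\cP(U_l,W)/\mathfrak b\cong D\otimes_{\cO[\Delta]}\Lambda/\mathfrak b$, where $D$ is a $T$-stable direct summand of $S(U',W)_\m$ for a good level $U'$. Here $\Delta$ is a finite quotient of $\Z_l^g$, with kernel as small as we like, which acts by diamond operators. The module $D$ is free over $\cO[\Delta]$ (respectively $\F[\Delta]$).
\item[(P3)] Let $\xi=(\mu,\theta)$ be a type. Let $\sigma(\theta)$ be a lattice in the representation of $U_l$ attached to $\theta$ by the inertial local Langlands correspondence; it occurs in every irreducible principal series with inertial parameter $\theta$. Put $\cP(\xi)=\cP(U_l,W_\mu\otimes\sigma(\theta)^\vee)$. Then $R_\infty$ acts on $\cP(\xi)$ through its quotient $R^\xi_\infty$ of type $\xi$, and the support is a union of irreducible components of $\Spec R_\infty^\xi$. The $\Qlbar$-points of the support above the augmentation of $\Lambda$ are the automorphic lifts of type $\xi$ and tame level $U^l$. The Bernstein centre acts on $\cP(\xi)[1/l]$ through the map to $R_\infty^\xi[1/l]$ which interpolates the local Langlands correspondence.
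\end{enumerate}
Property (P1) follows from projectivity, and (P2) from the construction of $M_\infty$ as a limit over Taylor--Wiles levels. For (P3) see Lemmas 4.17 and 4.18 and Theorem 4.19 of \cite{six}, whose proofs do not change when all places above $l$ are treated together. By (P1), Lemma \ref{lem:hecke} also holds for $\cP(U_l,-)$.

Let $\Omega$ be an algebraic closure of the completion of the fraction field of $\Lambda$ for the $\varpi$-adic valuation.

\begin{prop}\label{prop:change}
Let $\xi$ be adapted to $b$. The following are equivalent.
\begin{enumerate}
\item The support of $\cP(\xi)$ has an irreducible component on which $\inf\val(Q_b)=0$.
\item Some system of eigenvalues $y:R_\infty^\xi\to\Omega$ occurring in $\cP(\xi)\otimes_\Lambda\Omega$ sends $Q_b$ to a unit of the valuation ring.
\end{enumerate}
If they hold for one type adapted to $b$, then they hold for all such types.
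\end{prop}
\begin{proof}
Let $\Spec B$ be an irreducible component of the support. By (P1), $B$ is a domain which is finite and torsion-free over $\Lambda$. The systems $y$ are the $\Lambda$-embeddings of these rings $B$ into $\Omega$. The element $Q_b$ is integral over $B$, so its minimal polynomial over the fraction field of $\Lambda$, of degree $d$ say, has coefficients in $\Lambda$. If it is congruent to $X^d$ modulo $\varpi$, then $\val(Q_b)\ge\val(\varpi)/d$ at every point of $B$. Otherwise it has a unit root in $\Omega$. So (1) implies (2). Conversely, if $\val(Q_b)$ is bounded away from zero on $B$, then $Q_b^N/\varpi$ is integral over $B$ for some $N$ \cite[Proposition 7.3.6]{dJ}, so that $y(Q_b)$ is not a unit.

Now assume (2), and let $\xi'=(\mu',\theta')$ be another type adapted to $b$. We omit the index $v$ from the notation. The group $G(F_l^+)$ acts smoothly and admissibly on
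\[\mathcal V_\mu=\varinjlim_J\cP(J,W_\mu)\otimes_\Lambda\Omega.\]
By (P3), $\mathcal V_\mu$ has an irreducible subquotient $\pi$ whose supercuspidal support is given by the Weil--Deligne representation at $y$.

The Newton polygon at $y$ lies above the Hodge polygon, because the normalised traces of $\phi$ on the exterior powers are integral over $B$. Each $y(t_j)$ is a unit. So the two polygons coincide, and the characters of this Weil--Deligne representation can be written as $\alpha_j=\psi_jx^{h_j}$, where $\psi_j$ is a unit-valued character extending $\xi_j$ and $\psi_1\cdots\psi_j(\phi)\equiv y(t_j)$. As $y(Q_b)$ is a unit, the $\psi_j$ are unlinked. Hence $\pi$ is an irreducible principal series.

Let $I_1\subset U_l$ be the upper triangular pro-$l$ Iwahori subgroup. For $z=\diag(x_1,\dots,x_n)$ with $\val(x_1)\ge\dots\ge\val(x_n)$, put
\[[z]=(w_0\mu)(z)^{-1}[I_1zI_1].\]
These operators commute and preserve $\cP(I_1,W_\mu)$. The Jacquet module of $\pi$ contains every ordering of the $\alpha_j$. So $\cP(I_1,W_\mu)\otimes\Omega$ contains the system of unit eigenvalues
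\begin{equation}\label{eq:U}
[z]\longmapsto\prod_j(\psi_j\epsilon^{j-1})(x_j).
\end{equation}

Projection onto the lowest weight space gives a surjection $\cP(I_1,W_\mu/\varpi)\to\cP(I_1,\F)$ which commutes with all the $[z]$. Its kernel is killed by $[z]$ when the $\val(x_j)$ are strictly decreasing at every $v$. Thus the reductions of the systems of unit eigenvalues in $\cP(I_1,W_\mu)\otimes\Omega$ do not depend on $\mu$. It follows that $\cP(I_1,W_{\mu'})\otimes\Omega$ contains a system \eqref{eq:U} with characters $\psi_j'\equiv\psi_j$.

The characters $\alpha_j'=\psi_j'x^{h'_j}$ are tame, because the level is $I_1$. Their restrictions to $\cO_K^\times$ are congruent to the $\theta'_j$, since $\bar\xi_j=\bar\xi'_j$, and are therefore equal to them. As $\xi'$ is adapted to $b$, the $\psi'_j$ are unlinked. So the principal series attached to the $\alpha'_j$ is irreducible. By Frobenius reciprocity it is a subquotient of $\mathcal V_{\mu'}$, and it contains $\sigma(\theta')$. By (P3), some system $y'$ occurring in $\cP(\xi')\otimes\Omega$ satisfies
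\[y'(t_j)\equiv\psi'_1\cdots\psi'_j(\phi)\equiv y(t_j).\]
Thus $y'(Q_b)$ is a unit.
\end{proof}

\subsection{}
We can now prove Theorem A. Recall that $F$ satisfies the conditions stated there.

\begin{thm}\label{thm:main}
Let $\rbar:G_F\to\GL_n(\Flbar)$ be potentially diagonalizably modular, and assume that $\rbar(G_{F(\zeta_l)})$ is adequate. Let $a$ be a Serre weight with lift $\lambda$. The following are equivalent.
\begin{enumerate}
\item $a\in\Wgeom(\rbar)$.
\item For every $N\ge0$ there is a good level $U$ with $T^NS(U,F_a)_\m\ne0$.
\item For every $\delta>0$, $\rbar$ has an automorphic lift of weight $\lambda$, level prime to $l$ and slope less than $\delta$.
\end{enumerate}
In particular, $\rbar$ is modular of every weight in $\Wgeom(\rbar)$.
\end{thm}
\begin{proof}
Assume (1). Choose $b_v\preceq a_v$ with $\rbar|_{G_{F_v}}\in\cX_{b_v}$, and choose $\theta$ so that $(\kappa,\theta)$ is adapted to $b$. Lemma \ref{lem:comp}(1) gives components $C_v$ of this type with $\inf_{C_v}\val(Q_{b_v})=0$. Theorem \ref{thm:lift} gives an automorphic lift $r$ lying on them. We patch at a tame level at which $r$ occurs.

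By (P3), the support of $\cP(\kappa,\theta)$ contains an irreducible component of $\Spec R_\infty^{(\kappa,\theta)}$ through $r$. This component is a product of components of the local lifting rings and a formal polydisc. Its factors at $l$ are the $C_v$, because the generic fibres there are regular. So condition (1) of Proposition \ref{prop:change} holds for $(\kappa,\theta)$, and hence condition (2) holds for $(\lambda,1)$. By \eqref{eq:Tt}, $T$ has a unit eigenvalue on $\cP(U_l,W_\lambda)\otimes\Omega$. Thus its characteristic polynomial over $\Lambda$ has a non-leading coefficient $c$ which is not divisible by $\varpi$.

It follows that $T$ is not nilpotent on $\cP(U_l,W_\lambda/\varpi)$. By Lemma \ref{lem:hecke}, it is not nilpotent on $\cP(U_l,F_a)$. So for each $N$ there is an open ideal $\mathfrak b$ such that $T^N\ne0$ on $\cP(U_l,F_a)/\mathfrak b$, and (P2) gives (2).

By (P2) again, $c$ lies in $\cO[[\Z_l^g]]$. We may assume that $\delta<\val(\varpi)$. There is a character $\zeta$ of $\Z_l^g$ of finite order with $\val c(\zeta)<\delta$. Indeed, if the coordinates of $\zeta$ have large and rapidly increasing orders, then the lexicographically first monomial of $c\bmod\varpi$ dominates. Apply (P2) with $\mathfrak b$ the kernel of the map $\Lambda\to\cO[\zeta]/\varpi$ given by $\zeta$ and $z_i\mapsto0$, and with $\Delta$ so large that $\zeta$ factors through it. The characteristic polynomial of $T$ on $D\otimes_{\cO[\Delta],\zeta}\Qlbar$ then has a non-leading coefficient of valuation less than $\delta$. So it has a root of valuation less than $\delta$. By \eqref{eq:Tt} this gives (3).

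Proposition \ref{prop:slope} shows that (3) implies (1).

Finally, suppose that $a_v\notin\Wgeom(\rbar|_{G_{F_v}})$ for some $v$. Let $R$ be the lifting ring of type $(\lambda_v,1)$, and put $t=t_1\cdots t_n$. By Proposition \ref{prop:slope}, $\val(t)$ is bounded away from zero on $R$. So $t^N/\varpi$ is integral over $R$ for some $N$, say of degree $d$, and $t^{Nd}\in\varpi R[t]$. For any good level $U$, the Galois representation with values in the Hecke algebra makes $S(U,W_\lambda)_\m$ an $R$-module. By \eqref{eq:Tt}, $t$ acts on it as a unit multiple of $\prod_jT_{v,j}$. Hence $T^{Nd}$ kills $S(U,W_\lambda/\varpi)_\m$, and so also its subquotient $S(U,F_a)_\m$. Since $Nd$ is independent of $U$, (2) fails.
\end{proof}

Combining the theorem with Propositions \ref{prop:two} and \ref{prop:parabolic} gives the following explicit statement. For a character $\chibar$, let $\Wexp(\chibar)$ be the set of $a$ with $\chibar_{a,1}=\chibar|_{I_K}$.

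\begin{cor}
Let $\rbar$ be as in Theorem \ref{thm:main}. Suppose that each $\rbar|_{G_{F_v}}$ has a filtration as in Proposition \ref{prop:parabolic}, with graded pieces $\rhobar_{v,i}$ of dimension at most two. Then $\rbar$ is modular of every Serre weight $a$ such that $a_v^{(i)}\in\Wexp(\rhobar_{v,i}\otimes\ebar^{\,n_{v,i-1}})$ for all $v$ and $i$.
\end{cor}

It remains to discuss the hypothesis of potential diagonalizability.

\begin{prop}\label{prop:auto}
Suppose that $\rbar$ is modular and that $\rbar(G_{F(\zeta_l)})$ is adequate. Then $\rbar$ is potentially diagonalizably modular in each of the following cases.
\begin{enumerate}
\item $n=2$.
\item $n=3$ and $l\ge5$.
\item Condition (3) of Theorem \ref{thm:main} holds for some Serre weight.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Each $\rbar|_{G_{F_v}}$ has a potentially diagonalizable crystalline lift with distinct Hodge--Tate weights \cite[Theorem 6.4.4]{EG}. For $n=2$, Theorem 3.1.2 of \cite{BLGG} gives an automorphic lift connected to any such local lifts.

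(2) At each $v\mid l$ choose three distinct characters of $\cO_{F_v}^\times$ of $l$-power order. Restrict the associated principal series type \cite{Roche} to the pro-$l$ Sylow subgroup $J$ of its domain. This gives a character $\vartheta$ of $J$ with trivial reduction, so $S(U^lJ,\vartheta^{-1})_\m\ne0$ for some good level $U$. An eigenform in this space gives an automorphic lift of weight $0$. Its inertial type at $v$ consists of tame twists of the three characters. These are distinct, so the lift is potentially crystalline. By \cite[Theorem 1.1]{BLL}, for $l\ge5$ every three-dimensional potentially crystalline representation of weight $0$ is potentially diagonalizable.

(3) An automorphic lift of small enough slope lies on almost ordinary components. We patch at its tame level. By Lemma \ref{lem:comp}(2) and Proposition \ref{prop:Y}(3), condition (1) of Proposition \ref{prop:change} holds for $(\lambda,1)$ and some $b$. So it holds for the type $(\kappa,\theta)$ adapted to $b$. The resulting component of the support is finite and surjective over $\Spec\Lambda$, so by (P3) it contains an automorphic lift. This lift lies on almost ordinary components, and Theorem \ref{thm:pd} applies.
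\end{proof}

\appendix
\section{Families of $\varphi$-modules}\label{app}
\subsection{Extending the Galois action}
Choose compatible $l$-power roots of $\pi_K$. Put $K_m=K(\pi_K^{1/l^m})$ and $K_\infty=\bigcup K_m$. These roots define an element $u$ of the tilt $\mathbf C^\flat$ of the completion of $\overline K$. We write $\ord$ for the valuation with $\ord(u)=1$, and for a matrix we take the minimum over its entries. For $g\in G_{K_m}$ we have $\ord(g(u)/u-1)\ge l^m$.

Fix $k\hookrightarrow\Flbar$, and let $A$ be an $\Flbar$-algebra of finite type. Put $\tilde A=A\,\widehat\otimes_k\mathbf C^\flat$. Let $\Phi$ be the $A$-linear $q$-power Frobenius of $\tilde A$ and of $A((u))$. A \emph{$\Phi$-module} over either ring is a projective module of rank $n$ with a semilinear map $\Phi$ whose linearisation is bijective.

We use \cite[Proposition 2.7.8]{EG}, passing to the factor of $A\otimes_{\F_l}k$ given by our embedding and to $\Phi=\varphi^f$. It says that an $A$-point of the Emerton--Gee stack of $K$ is a $\Phi$-module over $\tilde A$ with a commuting continuous semilinear action of $G_K$. It also says that $M\mapsto M\otimes\tilde A$ is an equivalence from $\Phi$-modules over $A((u))$ to $\Phi$-modules over $\tilde A$ with such an action of $G_{K_\infty}$. The unramified character $\phi\mapsto\beta$ has a Galois-invariant basis on which $\Phi=\beta$.

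The next lemma is a form of the canonical action of Caruso and Liu \cite{CL}; compare \cite[\S4.5]{EG}.

\begin{lem}\label{lem:can}
Let $M$ be a free $\Phi$-module over $A((u))$ whose matrix $X$ satisfies $\ord X+\ord X^{-1}\ge-h$. Suppose that $l^m\ge2h+1$. Then $M\otimes\tilde A$ has a unique continuous action of $G_{K_m}$ which commutes with $\Phi$ and whose matrices satisfy $\ord(C_g-1)\ge h+1$. It extends the action of $G_{K_\infty}$, commutes with base change in $A$, and is unaffected by changes of basis in $\GL_n(A[[u]])$. Moreover:
\begin{enumerate}
\item If $M$ comes from an $A$-point of $\cX_K$, then for large $m$ this is the restriction of the given action of $G_K$.
\item If $A=\Flbar$ and $X$ is upper triangular with diagonal entries $\beta_ju^{(q-1)r_j}$, then the representation is upper triangular, with unramified diagonal characters $\phi\mapsto\beta_j$.
\item If $A=\Flbar$ and $M$ is trivial, then so is the representation.
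\end{enumerate}
\end{lem}
\begin{proof}
Commutation with $\Phi$ says that $C_g$ is fixed by $C\mapsto X\Phi(C)g(X)^{-1}$. We have $\ord(Xg(X)^{-1}-1)\ge l^m-h\ge h+1$, and $qr-h\ge r+1$ for $r\ge h+1$. So this map is a contraction of the ball $\ord(C-1)\ge h+1$. Its fixed point is continuous in $g$. The cocycle relation and the stated compatibilities follow from uniqueness.

For (1), the $g\in G_K$ whose matrix lies in the ball form an open set containing $G_{K_\infty}$. By compactness this set contains some $G_{K_m}$.

For (2), the iteration preserves upper triangular matrices, and by uniqueness the diagonal entries of $C_g$ are $(g(u)/u)^{r_j}$.

For (3), write $X=Y^{-1}\Phi(Y)$. Then $(q-1)\ord Y\ge\ord X$ and $(q-1)\ord Y^{-1}\ge\ord X^{-1}$. So the fixed point $Y^{-1}g(Y)$ lies in the ball, and equals $C_g$.
\end{proof}

\subsection{A variety of matrices}
Fix integers $r_1<\dots<r_n$. Put $\nu_j=(q-1)r_j$ and $N_j=\nu_1+\dots+\nu_j$. Let $\cS$ be the reduced scheme of Laurent series matrices $X$ with
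\[\ord(\wedge^jX)\ge N_j\quad(1\le j<n),\qquad\ord(\det X)=N_n.\]
They satisfy the hypothesis of Lemma \ref{lem:can} with $h=\nu_n-\nu_1$. Let $c_j(X)$ be the constant term of $u^{-N_j}\tr\wedge^jX$, and put $c_0=1$. These functions are invariant under the integral changes of basis $X\mapsto Y^{-1}X\Phi(Y)$.

Fix a large $N$. Adding to $X$ a matrix divisible by $u^N$ preserves $\cS$. By the same contraction argument as above, it amounts to an integral change of basis, over any $A$. Let $\cS_N\subset\cS$ be the affine variety of matrices whose entries are Laurent polynomials of degree less than $N$. Truncation makes it a retract of $\cS$. Now $\cS$ is a torsor under the positive loop group over a Schubert variety in the affine Grassmannian, and the latter is irreducible and normal \cite{Fal}. So $\cS_N$ is irreducible and normal.

\begin{lem}\label{lem:tri}
If $X\in\cS(\Flbar)$ and all $c_j(X)$ are non-zero, then after an integral change of basis $X$ is upper triangular, with diagonal entries $(c_j/c_{j-1})u^{\nu_j}$.
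\end{lem}
\begin{proof}
Modulo $u$, the matrix $u^{-\nu_1}X$ has rank at most one and trace $c_1\neq0$. Lift an eigenvector with eigenvalue $c_1$, and apply $c_1^{-1}u^{-\nu_1}\Phi$ repeatedly. The limit is a primitive vector $x$ with $\Phi x=c_1u^{\nu_1}x$. The matrix $X'$ of the quotient by $x$ satisfies the conditions defined by $\nu_2,\dots,\nu_n$, and $c_{j+1}(X)=c_1(X)c_j(X')$. We conclude by induction.
\end{proof}

\begin{lem}\label{lem:kisin}
Suppose that $X,X'\in\cS_N(\Flbar)$ define trivial $\Phi$-modules, and that the same functions $c_j$ vanish at $X$ and $X'$. Then $X$ and $X'$ are joined by a chain of irreducible varieties mapping to $\cS_N$, all of whose closed points define trivial $\Phi$-modules.
\end{lem}
\begin{proof}
Let $e_1,\dots,e_n$ be a basis of the trivial $\Phi$-module fixed by $\Phi$. Let $V$ be the variety of lattices in it on which $\Phi$ has a matrix in $\cS$. It is closed in the affine Grassmannian, and it is bounded by the proof of Lemma \ref{lem:can}(3), so it is projective. A basis for the universal lattice can be chosen locally on $V$, and the group of changes of basis is connected. So, after truncation, it suffices to show that two lattices at which the same $c_j$ vanish lie in the same connected component of $V$.

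The $c_j$ are regular functions on $V$, so they are constant on each connected component. Fix a component, and let $\mathcal J$ be the set of $j$ such that $c_j\ne0$ on it. The component is stable under $\GL_n(\Flbar)$. By Borel's fixed point theorem it contains a lattice
\[\fM_d=\bigoplus_iu^{d_i}\Flbar[[u]]e_i,\qquad d_1\le\dots\le d_n.\]
For every subset $I\subset\{1,\dots,n\}$ we have
\begin{equation}\label{eq:I}
(q-1)\sum_{i\in I}d_i\ge N_{|I|}.
\end{equation}
If equality holds for $I=\{1,\dots,j\}$ with $j<n$, then
\[(q-1)d_j\le\nu_j<\nu_{j+1}\le(q-1)d_{j+1}.\]
It follows that equality holds in \eqref{eq:I} exactly when $I=\{1,\dots,j\}$ with $j\in\mathcal J$. Cut $\{1,\dots,n\}$ into intervals at the elements of $\mathcal J$. The sum of the $d_i$ over each interval depends only on $\mathcal J$.

Suppose that $d_{i'}\ge d_i+2$ for some $i<i'$ in the same interval. Let $d'$ be obtained by adding $1$ to $d_i$ and subtracting $1$ from $d_{i'}$. The lattices strictly between $\fM_d\cap\fM_{d'}$ and $\fM_d+\fM_{d'}$ form a projective line. Those other than $\fM_{d'}$ have the basis obtained from that of $\fM_d$ by replacing $u^{d_i}e_i$ with $u^{d_i}e_i+xu^{d_{i'}-1}e_{i'}$, for $x\in\Flbar$. The matrix of $\Phi$ in this basis is $\diag(u^{(q-1)d_j})$, with one further entry
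\[x\bigl(u^{(q-1)d_{i'}-q}-u^{(q-1)d_i-1}\bigr)\]
in position $(i',i)$. This entry has order at least $(q-1)d_i-1$.

Consider a minor with set of columns $I$. The further entry contributes only if $i\in I$ and $i'\notin I$, and it then lowers the order by at most one. For such $I$ the inequality \eqref{eq:I} is strict. So the whole projective line lies in $V$.

We may therefore replace $d$ by $d'$, reordered, without leaving the component. This decreases $\sum d_j^2$. After finitely many steps the entries of $d$ in each interval differ by at most one. Such a $d$ is determined by $\mathcal J$, so the component is too.
\end{proof}

\subsection{Proof of Proposition \ref{prop:connect}}
Let $(\Gamma,s,y)$ be either of the two curves. We are free to shrink $\Gamma=\Spec A$ around $s$. Let $M$ be the associated $\Phi$-module over $A((u))$. The reflexive hull of any lattice in $M$ is projective over the regular two-dimensional ring $A[[u]]$, so we may assume that $M$ is free. Put $\beta_j=t_j/t_{j-1}$; these are units away from $s$.

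\emph{Step 1: a flag.} We claim that over a dense open subset of $\Gamma$, the module $M$ has a basis $x_1,\dots,x_n$ in which $\Phi$ is upper triangular with diagonal entries $\beta_j$.

Work away from $s$, and let $\fM$ be the lattice spanned by some basis. For large $H$, the map $\Phi-\beta_1$ is bijective on $u^H\fM$, and its kernel is contained in $u^{-H}\fM$. The same holds on every fibre. So this kernel is the kernel of a map of finite free modules, and its formation commutes with base change over a dense open subset. It is non-zero on each fibre, by rigidity. Hence on a smaller open subset there is an $x_1$ with $\Phi x_1=\beta_1x_1$ which is part of a basis. On each fibre $x_1$ lies in the first block, so the fibres of the quotient have block filtrations with eigenvalues $\beta_2,\dots,\beta_n$. The claim follows by induction.

\emph{Step 2: a map to $\cS_N$.} Choose $r_1<\dots<r_n$ with large gaps, the same for both curves. In the basis $u^{r_j}x_j$, the matrix of $\Phi$ is $B\diag(u^{\nu_j})$, where $B$ is integral and upper triangular with diagonal entries $\beta_j$. So it lies in $\cS$, and $c_j=t_j$. The affine Grassmannian is ind-proper, so the lattice spanned by this basis extends over all of $\Gamma$. Choosing a basis of it near $s$ and truncating, we obtain a morphism $\Gamma\to\cS_N$. Under this morphism the universal $\Phi$-module pulls back to $M$, and $c_j$ pulls back to $t_j$.

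For large $m$, Lemma \ref{lem:can} gives a morphism $\cS_N\to\cX_{K_m}$. By part (1) of that lemma we may assume, for both curves, that its composite with $\Gamma\to\cS_N$ is the restriction to $K_m$ of the given family.

\emph{Step 3: a lift to $\cY_{K_m}$.} Let $\cS_N^\circ$ be the dense open subset where the $c_j$ are non-zero and the ratios $c_j/c_{j-1}$ are distinct. By Lemmas \ref{lem:tri} and \ref{lem:can}(2), the representation at each of its closed points has a block filtration with eigenvalues $c_j/c_{j-1}$.

The scheme $\cS_N\times_{\cX_{K_m}}\cY_{K_m}$ is finite over $\cS_N$. Over $\cS_N^\circ$, consider its reduced closed subscheme where $t_j=c_j$ for all $j$. By Lemma \ref{lem:rigid} this maps bijectively to $\cS_N^\circ$, so it is irreducible. Let $Z$ be its closure. Then $Z\to\cS_N$ is finite, surjective and generically purely inseparable. Since $\cS_N$ is normal, it is a universal homeomorphism. We obtain a continuous map
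\[\eta:\cS_N\longrightarrow|\cY_{K_m}|\]
lying over the map to $\cX_{K_m}$, with $t_j\circ\eta=c_j$.

The restriction of $y$ to $K_m$ is a section of $\Gamma\times_{\cX_{K_m}}\cY_{K_m}$. Rigid points remain rigid over the totally ramified extension $K_m$, with the same values of the $t_j$. So by the uniqueness in Lemma \ref{lem:rigid}, this section lies in the pullback of $Z$ away from $s$. As that pullback is closed, the same holds at $s$. Thus $y_i(s_i)$ restricts to $\eta(X_i)$, where $X_i\in\cS_N$ is the image of $s_i$.

\emph{Step 4: conclusion.} The points $X_1$ and $X_2$ satisfy the hypotheses of Lemma \ref{lem:kisin}. By Lemma \ref{lem:can}(3), $\eta$ maps each variety of the resulting chain into the fibre of $\cY_{K_m}$ above the trivial representation. This fibre is a finite set of closed points. So $\eta$ is constant along the chain, and $\eta(X_1)=\eta(X_2)$. \qed

\end{document}
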